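# Linear specific heat of short-range disordered Ising systems in any dimension from the statistics of two-level excitations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Monthus and Le Doussal described the random field Ising chain at low temperature and large Imry–Ma length as a dilute gas of two-level excitations. We prove that such a description gives the exact leading entropy of finite-range Ising models with continuous random fields or bonds, in every dimension and at every disorder strength. This includes the Edwards–Anderson spin glass, with no assumption on its ground states. The entropy per site is $\frac{\pi^2}{6}\rho^*T+o(T)$, where $\rho^*$ is the largest density of finite zero-energy clusters among translation-invariant ground-state ensembles. The specific heat obeys the same law as a pointwise lower bound and on average over temperature. For the chain, we obtain the specific heat, the Edwards–Anderson parameter and the susceptibility at every coupling, and we compute the non-universal constant in the specific heat.

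## I. Introduction

### A. Two-level excitations at very low temperature

Independent two-level systems with density of states $\rho$ at zero energy have specific heat $\frac{\pi^2}{6}\rho T$ [1]. In disordered magnets the natural candidates are clusters of spins that can be flipped at little cost [2,3]. It is not obvious that they behave independently. Clusters overlap, some may be infinite, and the thermodynamic limit has to be taken before $T\to0$.

Monthus and Le Doussal [4] identified these excitations in the random field Ising chain at large Imry–Ma length. Treating them as independent, they recovered exact results of the Dyson–Schmidt method [5], but left the coefficient of the specific heat undetermined. They also observed that the cumulant identities of [6] hold at order $T$ without tilt symmetry. Related droplet calculations for elastic systems appear in [7]. Recent rigorous work on the chain concerns large coupling at fixed temperature [8].

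In dimension $d\ge2$ we know of no proof of the linear law, and it has been disputed. For the planar Gaussian spin glass, simulations support it [9]. A graph expansion instead gave $C\propto T^{1.55(8)}$, with a vanishing density of single-spin flips at zero energy [10]. Rigorous studies of spin glass excitations [11,12] address the geometry and multiplicity of ground states.

### B. Aim and main results

We consider spins $\sigma_x=\pm1$ on $\mathbb Z^d$ with Hamiltonian

$$\mathcal H(\sigma)=-\sum_X J_X\prod_{x\in X}\sigma_x .$$

The sets $X$ have diameter at most $R\geq1$ in the sup norm. The $J_X$ are independent and integrable, with translation-invariant laws, and some may be deterministic. Let $p$ be a uniformly continuous, hence bounded, probability density. We assume one of the following.

- **(F)** $d\ge1$, and the fields $J_{\{x\}}$ have density $p$.
- **(B)** $d\ge2$, the nearest-neighbour couplings have density $p$, and $J_X=0$ for odd $|X|$.

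Case (F) contains the random field Ising model, and case (B) the Edwards–Anderson model.

We write $\mathbb E$ for the disorder average, $\langle\cdot\rangle$ for the thermal average, $\langle\cdot\,;\cdot\rangle$ for the thermal covariance, and $\beta=1/T$. On the torus of side $L$, let $f_L$, $s_L=-f_L'$ and $C_L=Ts_L'$ be the averaged free energy, entropy and specific heat per site. By the usual surface estimate,

$$f_L(T)=f(T)+O(1/L)\quad\text{uniformly in }T\ge0, \tag{1}$$

and the same holds with free boundaries. We set $e_0=f(0)$.

#### 1. Results in arbitrary dimension

Section III A defines a class $\mathcal M$ of translation-invariant ensembles of infinite-volume ground states $\sigma$. Let $\sigma^A$ be $\sigma$ with the finite nonempty set $A$ flipped. For $\kappa\in\mathcal M$ put

$$\rho_A(\kappa)=\lim_{x\downarrow0}\frac{\kappa\big(\mathcal H(\sigma^A)-\mathcal H(\sigma)\le x\big)}{x},\qquad \rho(\kappa)=\sum_{A\ni0}\frac{\rho_A(\kappa)}{|A|}. \tag{2}$$

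Thus $\rho$ counts each cluster once up to translation. Let $\rho^*=\sup_{\mathcal M}\rho$ and $\gamma=\frac{\pi^2}{6}\rho^*$.

**Theorem 1.** *Assume (F) or (B). The limits in (2) exist and $\gamma$ is finite. If $p>0$ everywhere, then $\gamma>0$. As $T\to0$,*

$$f(T)=e_0-\tfrac12\gamma T^2+o(T^2). \tag{3}$$

*Moreover, as $T\to0$ with $LT^2\to\infty$,*

$$\frac{s_L(T)}{T}\to\gamma,\qquad \liminf\frac{C_L(T)}{T}\ge\gamma,\qquad \frac1T\int_0^T\Big|\frac{C_L(t)}{t}-\gamma\Big|\,dt\to0. \tag{4}$$

*Every limit point $\kappa$ of the thermal ensembles in this regime satisfies $\rho(\kappa)=\rho^*$.*

The cumulant identity of [4] extends to all local observables.

**Theorem 2.** *Let $O$ be a function of the spins in a fixed cube, even in case (B), and let $\lambda\in\mathbb R$. Uniformly in $L$, we have $\mathbb E\langle O;O\rangle=O(T)$ and*

$$\mathbb E\ln\langle e^{\lambda O}\rangle=\lambda\,\mathbb E\langle O\rangle+\tfrac{\lambda^2}{2}\,\mathbb E\langle O;O\rangle+o(T).$$

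*Each averaged thermal cumulant of order at least three is $o(T)$. If $p$ is Lipschitz, these $o(T)$ terms are $O(T^2)$.*

#### 2. Results for the chain

Take $\mathcal H=-J\sum\sigma_i\sigma_{i+1}-\sum h_i\sigma_i$, with $J>0$ and fields of density $p$. In infinite volume let $C=-Tf''$, $q_{EA}=\mathbb E\langle\sigma_0\rangle^2$ and $\chi=\beta\sum_y\mathbb E\langle\sigma_0;\sigma_y\rangle$.

**Theorem 3.** *For every $J>0$, with $\rho_l$ given explicitly by (17), as $T\to0$,*

$$\frac{C}{T}\to\gamma=\frac{\pi^2}{6}\sum_{l\ge1}\rho_l,\qquad \frac{1-q_{EA}}{T}\to2\sum_{l\ge1}l\rho_l,\qquad \chi\to2\sum_{l\ge1}l^2\rho_l .$$

*If the fields are centred with finite variance $g$, and $L_{IM}=4J^2/g$, then*

$$\gamma\sim\frac{\pi^2}{6L_{IM}}\sum_{l\ge1}\frac{p^{*l}(0)}{l}\qquad(J\to\infty), \tag{5}$$

*where $p^{*l}$ is the density of a sum of $l$ fields.*

For Gaussian fields the sum in (5) equals $\zeta(3/2)/\sqrt{2\pi g}$.

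#### 3. Plan of the paper

Section II treats a finite system in an arbitrary environment. Section III proves Theorem 1 by enclosing the entropy between two finite-cube estimates that differ by a surface term. Section IV treats the chain, and the Appendix proves (5).

## II. Equilibrium of a finite system in an arbitrary environment

### A. Statistics of the lowest levels

Let $\mathcal S$ be a finite set of states and $\tau:\mathcal S\to\{\pm1\}^n$ an injective map. Give the state $a$ the energy

$$\varepsilon(a)=W(a)-\sum_{i=1}^n h_i\tau_i(a), \tag{6}$$

where the $h_i$ are independent with density $p$, and $W:\mathcal S\to\mathbb R$ is fixed but arbitrary. Later, $W$ will represent the rest of the lattice. **All estimates in this section are uniform in $W$.**

Ties have probability zero. Let $\Delta_1\le\Delta_2$ be the heights of the second and third levels above the lowest, with $\Delta_2=\infty$ if there are only two states. For $a\ne b$ let

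$$G_{ab}(x)=\mathbb P(a\text{ is lowest},\ b\text{ is second},\ \Delta_1\le x).$$

Choose $i$ with $\tau_i(a)\ne\tau_i(b)$. Let $Q_{ab}$ be the event that $a$ and $b$ are each lowest among the states sharing their value of $\tau_i$. Let $t_{ab}$ be the value of $h_i$ at which $\varepsilon(a)=\varepsilon(b)$. Neither depends on $h_i$. Define

$$r_{ab}(W)=\tfrac12\,\mathbb E\big[p(t_{ab});\,Q_{ab}\big]=r_{ba}(W). \tag{7}$$

The next lemma is in the spirit of the isolation lemma and of Minami's estimate [13]. We write $\omega$ for the modulus of continuity of $p$.

**Lemma 1.**

(a) *$\mathbb P(\Delta_2\le x)=O(x^2)$.*

(b) *$G_{ab}(x)=r_{ab}x+O(x\omega(x)+x^2)$ for all $x>0$. The rate $r_{ab}$ is independent of the choice of $i$ and continuous in $W$.*

(c) *For each $i$, the sum of $r_{ab}$ over ordered pairs with $\tau_i(a)\ne\tau_i(b)$ is at most $\|p\|_\infty$.*

*Proof.* (a) Three distinct points of $\{\pm1\}^n$ lie on a sphere, so they are not collinear. For distinct $a,b,c$, the vectors $\tau(b)-\tau(a)$ and $\tau(c)-\tau(a)$ therefore have a nonzero $2\times2$ minor, of modulus at least 4. Conditioning on the other $n-2$ fields shows that $(\varepsilon(b)-\varepsilon(a),\varepsilon(c)-\varepsilon(a))$ has a density bounded by $\|p\|_\infty^2/4$. Now sum over triples.

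(b) The event defining $G_{ab}(x)$ is contained in $Q_{ab}\cap\{0<\varepsilon(b)-\varepsilon(a)\le x\}$, and their difference lies in $\{\Delta_2\le x\}$. The condition $0<\varepsilon(b)-\varepsilon(a)\le x$ places $h_i$ in an interval of length $x/2$ with endpoint $t_{ab}$. Integrating over $h_i$ gives the estimate.

It follows that $r_{ab}$ is the uniform limit of $G_{ab}(x)/x$. These functions do not involve $i$. They are continuous in $W$ because ties have probability zero.

(c) The events $Q_{ab}$ with $\tau_i(a)=1$ and $\tau_i(b)=-1$ are disjoint. ∎

### B. Reduction to two levels at order $T$

Let $\pi(a)\propto e^{-\beta\varepsilon(a)}$ be the Gibbs weights. For a function $F$ of probability vectors on $\mathcal S$, put

$$F_{ab}(x)=F\Big(\frac{\delta_a+e^{-x}\delta_b}{1+e^{-x}}\Big).$$

**Lemma 2.** *Suppose that $F$ is $\frac12$-Hölder, and that the $F_{ab}$ are $C^1$ with $|F_{ab}(x)|+|F_{ab}'(x)|=O(e^{-x/2})$ for $x\ge0$. Then*

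$$\mathbb E F(\pi)=T\sum_{a\ne b}r_{ab}\int_0^\infty F_{ab}(x)\,dx+o(T).$$

*If $p$ is Lipschitz, the error is $O(T^2)$.*

*Proof.* Keeping only the two lowest states changes $\pi$ by $O(e^{-\beta\Delta_2})$. By Lemma 1(a), this changes $\mathbb EF$ by $O(\mathbb Ee^{-\beta\Delta_2/2})=O(T^2)$. Next, for any $\phi$ with the decay assumed for $F_{ab}$, Lemma 1(b) gives

$$\int_0^\infty\phi(\beta x)\,dG_{ab}(x)=-\int_0^\infty\phi'(y)\,G_{ab}(Ty)\,dy=Tr_{ab}\int_0^\infty\phi(y)\,dy+o(T). \tag{8}$$

The error here is $O\big(T\int_0^\infty ye^{-y/2}\omega(Ty)\,dy+T^2\big)$. Take $\phi=F_{ab}$ and sum. ∎

We will use the integrals

$$\int_0^\infty\ln(1+e^{-x})\,dx=\int_0^\infty\frac{x\,dx}{1+e^x}=\frac{\pi^2}{12},\qquad \int_0^\infty\frac{x^2e^{x}\,dx}{(1+e^x)^2}=\frac{\pi^2}{6}. \tag{9}$$

The first two integrands add up to the entropy of a two-level system.

### C. Thermal cumulants at order $T$

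Apply Lemma 2 to $F=\ln\langle e^{\lambda O}\rangle-\lambda\langle O\rangle$. Put $\Phi(x)=\ln(1+e^x)$ and $z=\lambda(O(b)-O(a))$. Since $r_{ab}=r_{ba}$, the pairs $(a,b)$ and $(b,a)$ combine into

$$\int_{-\infty}^{\infty}\big[\Phi(x+z)-\Phi(x)-z\Phi'(x)\big]dx=\frac{z^2}{2}.$$

This is the integral computed in [4]. It holds because the second derivative of the left side in $z$ is $\int\Phi''=1$.

For the cumulant of order $k$, the corresponding integral is $(O(b)-O(a))^k\int_{\mathbb R}\Phi^{(k)}$, which vanishes for $k\ge3$. For $k=2$ we get

$$\mathbb E\langle O;O\rangle=\frac T2\sum_{a\ne b}r_{ab}\,\big(O(a)-O(b)\big)^2+o(T). \tag{10}$$

As shown in Section III A, the spins in a cube form a system of type (6), with a random $W$ independent of the $h_i$. Averaging over $W$ proves Theorem 2.

## III. Low-temperature thermodynamics in arbitrary dimension

### A. Notations and ground-state ensembles

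Let $B$ be a cube with $\ell$ sites per side. Its *interior* $B^\circ$ consists of the sites at distance greater than $R$ from the complement. We call $B\setminus B^\circ$ its *layer*.

- In case (F), let $\mathcal S_B=\{\pm1\}^B$, and let $\mathcal C_B$ be the set of singletons in $B$.
- In case (B), let $\mathcal S_B$ be $\{\pm1\}^B$ modulo a global flip, and let $\mathcal C_B$ be the set of nearest-neighbour bonds in $B$.

In both cases the variables $\tau_X(a)=\prod_{x\in X}a_x$, $X\in\mathcal C_B$, determine $a\in\mathcal S_B$.

We use the excitation metastates of Newman and Stein [11], which build on [14], in a disorder-averaged form.

**Definition.** $\mathcal M$ is the set of laws $\kappa$ of $(J,(\varepsilon_B)_B)$ with the following properties. The couplings $J$ have the prescribed law, each $\varepsilon_B:\mathcal S_B\to[0,\infty)$ has minimum zero, and:

1. $\kappa$ is translation invariant.
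2. For $B\subset B'$, $\varepsilon_B(a)$ is the minimum of $\varepsilon_{B'}$ over the extensions of $a$.
3. For $A\subset B^\circ$, $\varepsilon_B(a^A)-\varepsilon_B(a)=\mathcal H(a^A)-\mathcal H(a)$.
4. The function $W_B=\varepsilon_B+\sum_{X\in\mathcal C_B}J_X\tau_X$, shifted to vanish on the all-plus state, is independent of $(J_X)_{X\in\mathcal C_B}$.

By property 4, $\varepsilon_B$ has the form (6) up to a constant, so its minimizer is almost surely unique. By property 2 these minimizers define a configuration $\sigma$, up to a global flip in case (B). By property 3, no finite flip lowers the energy of $\sigma$.

Let $\pi_B$ be the marginal on $\mathcal S_B$ of the Gibbs measure on the torus. The *thermal ensemble* $\kappa_{L,T}$ is the law of the couplings and of the functions

$$\varepsilon_B(a)=-T\ln\big[\pi_B(a)/\max\pi_B\big].$$

**Lemma 3.** *As $L\to\infty$ and $T\to0$, the ensembles $\kappa_{L,T}$ are tight, and their limit points lie in $\mathcal M$.*

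*Proof.* Tightness follows from $\varepsilon_B\le2\sum_{X\cap B\ne\emptyset}|J_X|$. Properties 1 and 3 hold exactly on a large torus. So does property 4, because $\pi_B(a)$ is proportional to $\exp(\beta\sum_{X\in\mathcal C_B}J_X\tau_X(a))$ times a function of $a$ and the remaining couplings. Property 2 holds up to an error $T\ln|\mathcal S_{B'}|$. All four pass to weak limits. ∎

### B. Density of nearly degenerate excitations

Define the rate of all excitations seen in $B$, and the rate of those confined to its interior:

$$N_B(\kappa)=\sum_{a\ne b}\mathbb E\,r_{ab}(W_B),\qquad N_B^\circ(\kappa)=\sum_{\emptyset\ne A\subset B^\circ}\sum_a\mathbb E\,r_{a,a^A}(W_B).$$

By Lemma 1, both are continuous under weak convergence of the ensemble.

**Lemma 4.** *For $\kappa\in\mathcal M$, the limits $\rho_A$ exist, and*

$$\lim_{\ell\to\infty}\frac{N_B(\kappa)}{\ell^d}=\lim_{\ell\to\infty}\frac{N^\circ_B(\kappa)}{\ell^d}=\rho(\kappa)\le d\,\|p\|_\infty .$$

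*If $p>0$ everywhere, then $\rho_{\{0\}}(\kappa)>0$.*

*Proof.* Let $A\subset B^\circ$. By property 3, the cost of flipping $A$ in $\sigma$ is $\varepsilon_B(\sigma^A)$. If this cost is at most $x$, then either $\sigma^A$ is the second level in $B$, or $\Delta_2\le x$. Lemma 1 therefore gives

$$\rho_A=\sum_a\mathbb E\,r_{a,a^A}(W_B),\qquad N_B^\circ=\sum_{\emptyset\neq A\subset B^\circ}\rho_A. \tag{11}$$

The number of translates of $A$ inside $B^\circ$, divided by $\ell^d$, is at most one and tends to one. Hence $N_B^\circ/\ell^d\to\rho$.

Suppose that $b$ is not obtained from $a$ by an interior flip. Then $\tau_X(a)\ne\tau_X(b)$ for some $X\in\mathcal C_B$ contained in the layer. In case (B) this uses the connectedness of the layer, which holds for $d\ge2$. Summing Lemma 1(c) over these $X$ gives

$$0\le N_B-N_B^\circ=O(\ell^{d-1}). \tag{12}$$

Summing it over all of $\mathcal C_B$ gives $N_B\le d\ell^d\|p\|_\infty$.

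For positivity, let $0\in B^\circ$, let $a$ be all plus, and let $b=a^{\{0\}}$. Fix $W_B$. Take the couplings of $\mathcal C_B$ that touch $0$ in $[0,1]$, and all the others very large and positive. Only $a$ and $b$ satisfy all the large couplings, so $Q_{ab}$ occurs. If $p>0$, this has positive probability, and $r_{ab}>0$ by (7). ∎

### C. Free energy at low temperature

**An upper bound on the entropy.** Cover the torus by $\lceil L/(\ell-1)\rceil^d$ cubes such that neighbouring cubes overlap. Their states determine the configuration, up to one global sign in case (B). By subadditivity of the Shannon entropy $S$,

$$s_L(T)\le L^{-d}\ln2+L^{-d}\lceil L/(\ell-1)\rceil^d\;\mathbb E\,S(\pi_B).$$

Lemma 2 and (9) give $\mathbb ES(\pi_B)=\frac{\pi^2}{6}TN_B(\kappa_{L,T})+o(T)$, uniformly in $L$. Consider a sequence with $L\to\infty$, $T\to0$ and $\kappa_{L,T}\to\kappa$. Taking the limit at fixed $\ell$, and then letting $\ell\to\infty$ by Lemma 4, we obtain

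$$\limsup\frac{s_L(T)-L^{-d}\ln2}{T}\le\frac{\pi^2}{6}\rho(\kappa)\le\gamma. \tag{13}$$

By Lemma 3, every sequence with $L\to\infty$ and $T\to0$ has such a subsequence. So for each $\delta>0$ there are $T_0$ and $L_0$ such that

$$s_L(T)\le(\gamma+\delta)T+L^{-d}\ln2\qquad(T\le T_0,\ L\ge L_0).$$

Integrating from zero temperature and letting $L\to\infty$ gives

$$f(T)\ge e_0-\tfrac12\gamma T^2-o(T^2). \tag{14}$$

**Trial configurations.** Fix any $\kappa\in\mathcal M$, with ground state $\sigma$. Let $\Lambda$ be a cube of side $L$, a multiple of $\ell$, and let $\mathcal H_\Lambda$ be its Hamiltonian with free boundaries. Replacing $\sigma$ in $\Lambda$ by a minimizer of $\mathcal H_\Lambda$ cannot lower the total energy. Hence

$$\mathbb E\,\mathcal H_\Lambda(\sigma)\le L^de_0+O(L^{d-1}).$$

Tile $\Lambda$ by disjoint cubes of side $\ell$. No interaction meets two different interiors, so the costs of interior flips add exactly. Keeping only these configurations in the partition function,

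$$Z_\Lambda\ge e^{-\beta\mathcal H_\Lambda(\sigma)}\prod_B\ \sum_{A\subset B^\circ}e^{-\beta\varepsilon_B(\sigma^A)},$$

where the empty set is included. Each factor is at least 1. It is at least $1+e^{-\beta\Delta_1}$ when the second level of $B$ is an interior flip. Take logarithms, average, and let $L\to\infty$. Then (8) and (9) give

$$f(T)\le e_0-\frac{\pi^2}{12}\,\frac{N_B^\circ(\kappa)}{\ell^d}\,T^2+o(T^2).$$

Therefore $\limsup_{T\to0}(f(T)-e_0)/T^2\le-\frac{\pi^2}{12}N_B^\circ(\kappa)/\ell^d$. Let $\ell\to\infty$ and take the supremum over $\kappa$. Together with (14), this proves (3).

### D. Entropy and specific heat

Now let $T\to0$ with $LT^2\to\infty$. By (1) and (3), $f_L(t)=e_0-\gamma t^2/2+o(T^2)$ for $t\le2T$. Since $f_L$ is concave, for $0<\eta<1$,

$$\frac{f_L(T-\eta T)-f_L(T)}{\eta T}\le s_L(T)\le\frac{f_L(T)-f_L(T+\eta T)}{\eta T}.$$

The two bounds equal $(1\mp\eta/2)\gamma T+o(T)$, so $s_L(T)/T\to\gamma$. Comparison with (13) shows that every limit point $\kappa$ has $\rho(\kappa)=\rho^*$. In particular, the supremum is attained.

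For the specific heat, use $L^dC_L=\beta^2\,\mathbb E\langle\mathcal H;\mathcal H\rangle$. Take $\lfloor L/\ell\rfloor^d$ disjoint cubes and condition on all spins outside their interiors. The variance of $\beta\mathcal H$ is at least its mean conditional variance, which is a sum over the cubes.

Under a probability vector $q$, the variance of $\ln q$ is $\sum_{\{a,b\}}q_aq_b\ln^2(q_a/q_b)$. Apply this to the conditional weights in a cube and average over its layer. Since the probability of a layer configuration is at most one, each cube contributes at least

$$F(\pi_B)=\sum_{\{a,b\}}\pi_B(a)\,\pi_B(b)\,\ln^2\frac{\pi_B(a)}{\pi_B(b)},$$

the sum being over unordered pairs related by an interior flip.

Expanding the square shows that $F$ is $\frac12$-Hölder. Lemma 2 and (9) give $\mathbb EF=\frac{\pi^2}{6}TN_B^\circ(\kappa_{L,T})+o(T)$. Along any subsequence with limit $\kappa$, letting $\ell\to\infty$ last, we get

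$$\liminf\frac{C_L(T)}{T}\ge\frac{\pi^2}{6}\rho(\kappa)=\gamma .$$

Finally, fix $\eta\in(0,1)$. The last bound applies to every choice of $t\in[\eta T,T]$, so $C_L(t)/t\ge\gamma-o(1)$ uniformly on that interval. Also,

$$\int_{\eta T}^T\frac{C_L(t)}{t}\,dt=s_L(T)-s_L(\eta T)=\gamma(1-\eta)T+o(T).$$

Hence $\int_{\eta T}^T|C_L(t)/t-\gamma|\,dt=o(T)$. The interval $[0,\eta T]$ contributes at most $s_L(\eta T)+\gamma\eta T=2\gamma\eta T+o(T)$. Letting $\eta\to0$ completes the proof of Theorem 1. ∎

### E. Discussion: small, large and infinite clusters

It was found in [4] that small clusters dominate the specific heat of the chain. A version of this holds in every dimension. In case (F), Lemma 1(c) and (11) give $\sum_{A\ni0}\rho_A\le\|p\|_\infty$. Clusters of more than $n$ spins therefore contribute at most $\|p\|_\infty/n$ to $\rho$. In case (B), clusters with more than $n$ boundary bonds contribute at most $d\|p\|_\infty/n$.

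Infinite excitations can contribute to local variances through (10). By (12), they contribute nothing to the entropy at order $T$. This is why no choice between the droplet and replica pictures is needed.

If the ground state is almost surely unique, up to a flip in case (B), then $\rho(\kappa)$ does not depend on $\kappa$. This applies to the planar Gaussian random field model [14,15]. If ensembles with different densities coexist, an infinitesimal temperature selects those with the largest density.

For the planar Gaussian spin glass, the positivity of $\gamma$ and of $\rho_{\{0\}}$ rules out both asymptotic claims of [10] quoted in the Introduction.

## IV. The random field Ising chain at arbitrary coupling

### A. Effective fields

Summing out the spins to the left and to the right of site $i$ produces fields $u_i$ and $v_i$ on that site. They obey the standard recursions

$$u_{i+1}=\psi_T(u_i+h_i),\qquad v_{i-1}=\psi_T(v_i+h_i),\qquad \psi_T(x)=\frac T2\ln\frac{\cosh\beta(x+J)}{\cosh\beta(x-J)} .$$

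Here $\psi_0(x)=\max(-J,\min(x,J))$ and $|\psi_T-\psi_0|\le T$.

After reversing all signs if necessary, choose $\delta>0$ with $\mathbb P(h>2\delta)>0$, and an integer $n>2J/\delta$. Call a block of $n$ consecutive sites *good* if all its fields exceed $2\delta$.

At $T=0$, a good block sends every initial value to $J$. The recursions thus have unique stationary solutions. The fields $u_i$ and $v_i$ are independent, with a common law $m$ on $[-J,J]$. We write $w_\pm=m(\{\pm J\})$.

The class $\mathcal M$ is a single point. Indeed, by property 3, $\varepsilon_{B'}-\mathcal H_{B'}$ depends only on the two end spins of $B'$. Once $B'^\circ$ contains a good block on each side of $B$, these spins play no role in property 2. So $\varepsilon_B$ is, up to a constant, the energy of $B$ with the fields $u$ and $v$ at its ends. By Lemma 3, the thermal ensembles converge to this ensemble as $T\to0$.

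At $T>0$ the Gibbs measure is a Markov chain. The mean of $\sigma_k$ given $\sigma_{k-1}$ is affine in $\sigma_{k-1}$, with slope

$$t_k=\psi_T'(h_k+v_k)\in(0,1),\qquad \psi_T'(x)=\tfrac12\big[\tanh\beta(x+J)-\tanh\beta(x-J)\big].$$

Let $T\le\delta$. In a good block, $h_k+v_k<J$ implies $v_{k-1}\ge v_k+\delta$, which cannot happen $n$ times in a row. Every good block therefore contains a site with $h_k+v_k\ge J$, where $t_k\le\frac12$. Disjoint blocks are good independently, so

$$\mathbb E\prod_{k=1}^yt_k\le K\theta^y\qquad(T\le\delta), \tag{15}$$

with $K$ and $\theta<1$ independent of $T$.

### B. Exact statistics of the excitations

At $T=0$, compare the best configuration with $\sigma_k=+1$ to the best one with $\sigma_k=-1$. They differ on an interval $D_k\ni k$, on which all spins equal $\sigma_k$. This interval extends from $j$ to $j-1$ exactly when $|u_j|<J$, and from $j$ to $j+1$ exactly when $|v_j|<J$. It is almost surely finite.

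The two energies cross at $h_k=-u_k-v_k$. By (7) and (11),

$$\rho_A=\mathbb E\big[p(-u_k-v_k);\,D_k=A\big]\qquad(k\in A). \tag{16}$$

Only intervals contribute, and we write $\rho_l=\rho_{[1,l]}$. The event $D_l=[1,l]$ means that $|u_1|=|v_l|=J$ and that $|u_j|<J$ for $1<j\le l$. On this event $u_j=u_1+Y_{j-1}$, where $Y_j=h_1+\dots+h_j$. Define

$$q_l^\pm(y)=\mathbb E\big[p(\pm y-Y_{l-1});\ 0<\pm Y_j<2J\text{ for }1\le j<l\big].$$

Summing over the signs of $u_1$ and $v_l$ gives

$$\rho_l=w_+w_-\big[q_l^+(0)+q_l^-(0)\big]+w_-^2\,q_l^+(2J)+w_+^2\,q_l^-(2J). \tag{17}$$

The first term describes a domain wall with two optimal positions. The other two describe the creation or annihilation of a pair of walls. These are the excitations of types (a) and (c) in [4], now at arbitrary $J$.

### C. Edwards–Anderson parameter and susceptibility

Polarizing (10), and using (7) with the field $h_0$, gives

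$$\beta\,\mathbb E\langle\sigma_0;\sigma_y\rangle\to2\,\mathbb E\big[p(-u_0-v_0);\,y\in D_0\big]=2\sum_{A\ni0,y}\rho_A .$$

The case $y=0$ is the formula for $1-q_{EA}$. For $y>0$,

$$\langle\sigma_0;\sigma_y\rangle=\cosh^{-2}\!\big(\beta(u_0+h_0+v_0)\big)\prod_{k=1}^yt_k .$$

Averaging first over $h_0$ and then using (15), we find $0\le\beta\,\mathbb E\langle\sigma_0;\sigma_y\rangle\le2\|p\|_\infty K\theta^y$. Dominated convergence now gives $\chi\to2\sum_ll^2\rho_l$.

### D. Specific heat

Let $I_k$ be minus the logarithm of the conditional probability of $\sigma_k$ given $\sigma_{k-1}$. In a finite chain with free ends, $\beta\mathcal H$ equals $\sum_kI_k$ plus a constant. At fixed $T$ we have $t_k\le\tanh\beta J<1$, so the finite-chain quantities converge locally uniformly in $T$. This gives

$$C(T)=\sum_{y\in\mathbb Z}\mathbb E\langle I_0;I_y\rangle .$$

Let $\eta_k\le2\ln2$ be the entropy of $\sigma_k$ given $\sigma_{k-1}$, summed over the two values of $\sigma_{k-1}$. It depends only on $h_k+v_k$, and its average over $h_k$ alone is $O(T)$. The Markov property and the bound $|\langle I_0;\sigma_0\rangle|\le2\eta_0$ give

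$$|\langle I_0;I_y\rangle|\le\eta_0\,\eta_y\prod_{k=1}^{y-1}t_k\qquad(y\ge1).$$

Only $\eta_0$ depends on $h_0$. By (15), the average is $O(T\min(T,\theta^y))$. All terms with $y\ne0$ together contribute $O(T^2\ln(1/T))$.

For $y=0$, apply Lemma 2 to $F=\langle I_0;I_0\rangle$ on the sites $\{-1,0\}$. This $F$ is a polynomial in functions $x\ln^k\frac{x+x'}{x}$, $k=1,2$, of two Gibbs weights $x,x'$. They are homogeneous of degree one and $\frac12$-Hölder on $x+x'=1$, hence $\frac12$-Hölder on $[0,1]^2$.

If $a$ and $b$ agree at site $-1$, then $F_{ab}(x)=x^2e^x/(1+e^x)^2$. Otherwise $F_{ab}=0$. By (9) and (16),

$$\frac{C(T)}{T}\to\frac{\pi^2}{6}\,\mathbb E\big[p(-u_0-v_0);\,-1\notin D_0\big]=\frac{\pi^2}{6}\sum_l\rho_l .$$

Together with the Appendix, this proves Theorem 3. ∎

### E. Discussion: a soluble example

Take $p(h)=e^{-|h|/H}/(2H)$, one of the laws studied in [5]. Substitution in the recursion shows that $m$ has atoms $w_\pm=H/(2J+2H)$ and constant density $1/(2J+2H)$ between them. The formulas above give

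$$\gamma=\frac{\pi^2H}{12\,(J+H)^2},\qquad 1-q_{EA}\sim\frac{T}{J+H}.$$

The first expression agrees with (5), since here $g=2H^2$ and $\sum_lp^{*l}(0)/l=1/H$.

These results confirm the picture of [4] but correct two of its constants. At large $J$ the example gives $1-q_{EA}\approx T/J$, twice the value stated there. Also $\rho_1\approx p(0)/L_{IM}$, half the value stated there, because moving a wall across a site costs $2|h|$.

## V. Conclusion

The two-level law gives the exact leading entropy of finite-range Ising systems of types (F) and (B) in every dimension. The proof rests on two facts. The gap statistics in a cube can be controlled uniformly in the environment, and excitations that reach the boundary of the cube occur only at a surface rate.

Some questions remain open. Beyond the nearest-neighbour chain we prove (4), but not the pointwise upper bound $\limsup C/T\le\gamma$. We obtain no rate for the remainder in (3). The random bond model in a uniform field is not covered by our hypotheses.

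## Appendix: The chain at large Imry–Ma length

We prove (5). For a centred walk with bounded step density and variance $g$, we use the following classical facts [16].

- The mean ascending and descending ladder heights $\mu_\pm>0$ are finite, and $\mu_+\mu_-=g/2$.
- $\mathbb P(\pm Y_1>0,\dots,\pm Y_k>0)=O(k^{-1/2})$.
- $\|p^{*k}\|_\infty=O(k^{-1/2})$, and $p^{*k}(0)>0$ for large $k$.
- The measure $\sum_k\mathbb P(Y_k\in\cdot\,,\ Y_1,\dots,Y_k>0)$ is the renewal measure of the ascending ladder heights. Its mass on unit intervals is bounded.

**The atoms.** For $0\le y<2J$, the event $u_0\ge J-y$ is the event $u_{-1}\ge J-y-h_{-1}$. It is certain if $y+h_{-1}\ge2J$ and impossible if $y+h_{-1}<0$. Iterating, $w_+$ is the probability that $Y$ leaves $[0,2J)$ through the top.

Let $\nu$ be the exit time. Wald's identity $\mathbb EY_\nu=0$ gives

$$2Jw_++\mathbb E(Y_\nu-2J)^+=\mathbb E[-Y_\nu;\,Y_\nu<0]\ \longrightarrow\ \mu_-\qquad(J\to\infty).$$

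In particular $w_+=O(1/J)$. The overshoot term equals $\int\vartheta(2J-y)\,U(dy)$, where

$$\vartheta(z)=\mathbb E(h-z)^+,\qquad U=\sum_{k\ge0}\mathbb P(Y_k\in\cdot\,,\ k<\nu).$$

The function $\vartheta$ is decreasing and integrable on $[0,\infty)$, and $U$ has uniformly bounded mass on unit intervals. So the region $y<2J-M$ contributes little when $M$ is large, uniformly in $J$.

For fixed $M$, the walk reaches level $2J-M$ before becoming negative with probability $O(1/J)$. Its expected number of subsequent visits to $[2J-M,2J)$ before $\nu$ is bounded in terms of $M$ and $p$. The overshoot term thus tends to zero. The same argument applies to $-Y$, and

$$2Jw_\pm\to\mu_\mp .$$

**Single walls.** As $J\to\infty$, $q_l^\pm(0)$ increases to the density of returning to zero at step $l$ with $\pm Y_j>0$ at all intermediate steps. For almost every sequence of $l$ increments with sum zero, exactly one cyclic shift has this property. The limit is therefore $p^{*l}(0)/l$, which is summable in $l$.

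**Pairs of walls.** Consider a path counted by $q_l^+(2J)$, and let $k=\lfloor l/3\rfloor$. Its first $k$ increments have positive partial sums. So do its last $k$ increments, read backwards. The sum of the middle increments has density $O(l^{-1/2})$. Hence $q_l^+(2J)=O(l^{-3/2})$, uniformly in $J$.

For fixed $l$, we have $q_l^+(2J)\le p^{*l}(2J)\to0$. By dominated convergence, $\sum_lq_l^+(2J)\to0$. The same holds for $q_l^-$.

Inserting these limits in (17) gives

$$4J^2\sum_l\rho_l\ \longrightarrow\ 2\mu_+\mu_-\sum_l\frac{p^{*l}(0)}{l}=g\sum_l\frac{p^{*l}(0)}{l},$$

which is (5). ∎
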